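\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Ycal}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
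\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}

\title[Curves on Hilbert modular surfaces]{A Frobenius Relation and a Linear Bound on the Degree of Curves on Hilbert Modular Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a curve on a Hilbert modular surface $Y$ is either a modular or Shimura curve, or has degree at least $\vol(Y)/(17(\ell+1)^2)$, where $\ell$ is any split prime not dividing the level. As a consequence, the torsion primes of a non-isotrivial abelian surface with real multiplication over a complex curve of genus $g$ are $O(\sqrt{g+1})$. The implied constant is absolute and the exponent is optimal.
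\end{abstract}

\maketitle

\section{Introduction}

The gonality of the modular curve $X_1(N)$ grows like $N^2$. Abramovich \cite{Abramovich} proved a lower bound of this order, and van Hoeij and Smith \cite{vHS}, building on \cite{DvH}, proved the upper bound $[11N^2/840]$ for $N>8$. The genus also grows like $N^2$. So the largest order of a torsion point on a non-isotrivial elliptic curve over a complex curve of genus at most $g$ has order of magnitude $\sqrt g$.

This paper finds the corresponding rate for abelian surfaces with real multiplication. Their moduli spaces are Hilbert modular surfaces. A family of elliptic curves dominates its moduli space, but a one-parameter family of abelian surfaces does not. The problem is therefore to decide how small a curve on a large Hilbert modular surface can be.

That torsion is bounded in terms of $g$ is known. For full level structures this is due to Nadel \cite{Nadel} when $g\le1$ and to Hwang and To \cite{HwangTo} in general. Bakker and Tsimerman \cite{BT} bounded the torsion of abelian varieties with real multiplication, and Looper and Yap \cite{LooperYap} recently did so for all abelian varieties without isotrivial part, in terms of the dimension and the gonality. Related results are in \cite{Li,Mem,RT}. The estimates in \cite{BT} measure the part of a curve inside an embedded ball or cusp neighborhood, which is a small part of the surface. To our knowledge, none of these works gives the true rate of growth.

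Let $Y$ be a Hilbert modular surface of level $n$ for a real quadratic field $F$. Its volume $\vol(Y)$ is its orbifold Euler characteristic, and the degree of a curve is taken with respect to the log canonical bundle. We call the modular and Shimura curves on $Y$ \emph{special}. Our main result (Theorem~\ref{Main}) is that for every prime $\ell\nmid n$ that splits in $F$,
\begin{equation}\label{intro}
\deg C\ \geq\ \frac{\vol(Y)}{17\,(\ell+1)^2}\qquad\text{for every non-special curve } C\subset Y.
\end{equation}
For instance, if $2$ splits in $F$ and $n$ is odd, then $\deg C\ge\vol(Y)/153$. Linear growth in the volume is best possible, both as the level varies and as the field varies (Remark~\ref{sharp}).

Now let $B$ be a complex curve of genus $g$, and let $A$ be a non-isotrivial abelian surface over $\CC(B)$ such that $\End(A)\otimes\QQ$ contains a real quadratic field. We deduce from \eqref{intro} that if $A$ has a rational point of prime order $p$, then
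\[
p\ \leq\ c\,\sqrt{g+1}
\]
for an absolute constant $c$ (Theorem~\ref{torsion}). Thus the rate is the same as for $X_1(p)$. If the endomorphism ring is the maximal order of the field, also over $\overline{\CC(B)}$, then the whole torsion subgroup has order $O_\epsilon((g+1)^{2/3+\epsilon})$, and the exponent $2/3$ is optimal as well. For these surfaces we also bound the index of the monodromy group, away from a split prime, linearly in the Faltings height (Theorem~\ref{monodromy}).

Two stronger statements are not proved here. We do not remove the factor $(\ell+1)^2$, which for fixed $F$ can be taken to be $O(\log^2 2n)$. We also do not replace the genus of $B$ by its gonality.

The proof of \eqref{intro} goes through a gonality bound. The Eichler--Shimura relation at $\ell$ turns $C$ into a homologically trivial divisor, made of Hecke translates of Galois conjugates of $C$. If this divisor is nonzero, then it is the divisor of a function on a congruence cover of $Y$, and Abramovich's spectral argument shows that every such function has large degree. If it is zero, then $C$ is special. The idea of detecting special curves by comparing Galois conjugates with Hecke translates comes from Edixhoven's work on the Andr\'e--Oort conjecture \cite{Edixhoven}.

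Section~\ref{Prelim} collects the facts we need about Hilbert modular surfaces. Section~\ref{Functions} bounds the degree of a rational function, and Section~\ref{Degree} proves \eqref{intro}. The applications are in Section~\ref{Applications}. Appendix~\ref{Split} produces a small split prime, and Appendix~\ref{Notation} lists the notation.

\section{Preliminaries}\label{Prelim}

\subsection{Hilbert modular surfaces}\label{HMS}
A general reference is \cite{vdG}. Let $F$ be a real quadratic field with discriminant $D$, ring of integers $\Ocal$, and real embeddings $\xi\mapsto\xi^{(1)},\xi^{(2)}$. The norm of a fractional ideal $\fa$ is written $|\fa|$. Let $\Hcal$ be the upper half plane. The group $\GL_2(F)^+$ of matrices with totally positive determinant acts on $\Hcal^2$ with kernel $F^\times$. It preserves the forms
\[
\omega_i=\frac{dx_i\wedge dy_i}{2\pi y_i^2}\quad(i=1,2)\qquad\text{and}\qquad\omega=\omega_1+\omega_2 .
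\]

For an $\Ocal$-lattice $\Lambda\subset F^2$, the map $\SL(\Lambda)\to\SL(\Lambda/n\Lambda)\cong\SL_2(\Ocal/n\Ocal)$ is onto. Call its kernel $\Gamma(\Lambda,n)$. A \emph{congruence group of level $n$} is a group $\Gamma$ with $\Gamma(\Lambda,n)\subseteq\Gamma\subseteq\SL(\Lambda)$ for some $\Lambda$, and $Y=\Gamma\backslash\Hcal^2$ is then a \emph{Hilbert modular surface of level $n$}. A \emph{curve} on $Y$ is always closed, irreducible and algebraic. Put
\[
\vol(Y)=\int_Y\omega_1\wedge\omega_2,\qquad \deg C=\int_C\omega,
\]
and extend $\deg$ linearly to divisors. Passing to a cover of degree $k$ multiplies both quantities by $k$. By Siegel's formula \cite[Chapter IV]{vdG} and $\zeta_F(2)\ge\zeta(4)$,
\begin{equation}\label{Siegel}
\vol\bigl(\SL(\Lambda)\backslash\Hcal^2\bigr)=2\zeta_F(-1)=\frac{D^{3/2}\zeta_F(2)}{2\pi^4}\ \geq\ \frac{D^{3/2}}{180}.
\end{equation}

Suppose $\Gamma$ is torsion free, as $\Gamma(\Lambda,n)$ is for $n\ge3$. Then $Y$ is smooth. Adding finitely many cusps gives a normal projective surface $Y^*$, and resolving them gives a smooth projective surface $\overline Y$. The canonical sheaf $K_{Y^*}$ is the ample line bundle of modular forms of weight $2$, and
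\begin{equation}\label{degalg}
\deg C=K_{Y^*}\cdot C^*,
\end{equation}
where $C^*$ is the closure of $C$ in $Y^*$. We use the following two results.

\begin{theorem}[Serre \cite{Serre}]\label{CSP}
Every subgroup of finite index in $\SL(\Lambda)$ is a congruence group and has finite abelianization.
\end{theorem}

\begin{theorem}[Blomer and Brumley \cite{BB}]\label{gap}
Give a Hilbert modular surface $Y$ the product of the metrics of curvature $-1$. On the orthogonal complement of the constants in $L^2(Y)$, the spectrum of the Laplacian is bounded below by
\[
\lambda=2\left(\frac14-\Bigl(\frac7{64}\Bigr)^2\right)=\frac{975}{2048}.
\]
\end{theorem}

The bound in \cite{BB} is for cusp forms, at each of the two real places. The continuous spectrum lies in $[1/2,\infty)$, and the residual spectrum consists of the constants.

\subsection{Special curves}\label{SpecialCurves}
A \emph{branch} of a curve $C\subset Y$ is an irreducible analytic component of its preimage in $\Hcal^2$. The group $\Gamma$ permutes the branches transitively.

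\begin{definition}
A curve is \emph{special} if its branches are graphs $\{(z,\gamma z): z\in\Hcal\}$ with $\gamma\in\SL_2(\RR)$.
\end{definition}

These are the modular and Shimura curves studied by Hirzebruch and Zagier \cite{HZ}. The next lemma is of a standard kind, compare \cite{Edixhoven}.

\begin{lemma}\label{stabilizer}
Let $\Gamma$ be torsion free, and let $\tilde C$ be a branch of a non-special curve $C\subset Y$. Then the stabilizer of $\tilde C$ in $\Gamma$ has finite index in the stabilizer of $\tilde C$ in $\PSL_2(\RR)^2$.
\end{lemma}

\begin{proof}
The universal cover of the normalization $C^\nu$ of $C$ has a non-constant holomorphic map to $\Hcal^2$, so it is $\Hcal$. Since $C^\nu$ is algebraic, the deck group $\Pi$ is a lattice in $\PSL_2(\RR)$. We get a map $\phi=(\phi_1,\phi_2):\Hcal\to\tilde C$, which is the universal cover of the normalization of $\tilde C$.

Neither $\phi_i$ is constant. Suppose for instance that $\phi_2$ is. Under the second embedding, the image of $\Pi$ in $\Gamma$ fixes a point of $\Hcal$. So this image is commutative and consists of semisimple elements. Under the first embedding it then lies, after conjugation, in $\operatorname{SO}(2)$ or in the diagonal group. Hence $|(\phi_1-i)/(\phi_1+i)|$ or $\arg\phi_1$ descends to $C^\nu$. A bounded subharmonic function on an algebraic curve is constant, so $\phi_1$ is constant too, which is absurd.

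Let $G$ be the group of $\eta\in\PSL_2(\RR)$ such that $\phi\circ\eta=\rho(\eta)\circ\phi$ for some $\rho(\eta)\in\PSL_2(\RR)^2$. The element $\rho(\eta)$ is unique because the $\phi_i$ are open maps. Automorphisms of $\tilde C$ lift to $\Hcal$, so $\rho(G)$ is the full stabilizer of $\tilde C$. Also $\Pi\subseteq G$ and $\rho(\Pi)\subseteq\Gamma$. It remains to show $[G:\Pi]<\infty$.

The group $G$ is closed, since for a convergent sequence $\eta_k\in G$ the sequence $\rho(\eta_k)$ is bounded. Its Lie algebra is normalized by the Zariski dense group $\Pi$. So either $G$ is discrete or $G=\PSL_2(\RR)$. In the second case the pullback of the hyperbolic metric by $\phi_i$ is invariant, nonzero, and of curvature $-1$. It is then the hyperbolic metric, so both $\phi_i$ are M\"obius transformations and $C$ is special. Thus $G$ is discrete, and it contains the lattice $\Pi$ with finite index.
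\end{proof}

\subsection{Hecke operators and Frobenius}\label{Hecke}
Fix a split prime $\ell\Ocal=\fl_1\fl_2$ and an integer $n\ge3$ prime to $\ell$. By a theorem of Chevalley \cite[Th\'eor\`eme 1]{Chevalley}, there is a multiple $m$ of $n$, still prime to $\ell$, such that every unit $\equiv1\bmod m$ is the square of a unit $\equiv1\bmod n$. Let $\mathbf K$ be the kernel of $\GL_2(\widehat\Ocal)\to\GL_2(\Ocal/m\Ocal)$, and put
\[
\Lcal=\GL_2(\mathbb A_{F,f})/\mathbf K,\qquad \Ycal=\GL_2(F)^+\backslash(\Hcal^2\times\Lcal).
\]
An element $a\in\Lcal$ gives a lattice $\Lambda_a=F^2\cap a\widehat\Ocal^2$, and every lattice arises this way. By the choice of $m$, the image of $\Hcal^2\times\{a\}$ in $\Ycal$ is $\Gamma_a\backslash\Hcal^2$, where
\[
\Gamma_a=\{\gamma\in\SL(\Lambda_a):\ \gamma\equiv u\bmod m\ \text{ for some unit } u\equiv1\bmod n\}\ \subseteq\ \Gamma(\Lambda_a,n).
\]
The index of $\Gamma_a$ in $\SL(\Lambda_a)$ does not depend on $a$. So $\Ycal$ is a finite union of smooth Hilbert modular surfaces, and by \eqref{Siegel} they all have the same volume $V$.

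The variety $\Ycal$ and its compactification $\Ycal^*$ have canonical models over $\QQ$. Thus $\Aut(\CC)$ acts on the divisors of $\Ycal$, and by \eqref{degalg} it preserves degrees.

Since $\ell\nmid m$, we have $\Lcal=\Lcal_1\times\Lcal_2\times\Lcal'$, where $\Lcal_i$ is the set of $\ZZ_\ell$-lattices in $F_{\fl_i}^2=\QQ_\ell^2$. For a divisor $Z$ on $\Ycal$, let $Z_a$ be its pullback to $\Hcal^2\times\{a\}=\Hcal^2$. The \emph{Hecke operators} are given by
\begin{equation}\label{defT}
(T_iZ)_a=\sum_{a'}Z_{a'},\qquad (S_iZ)_a=Z_{a''}.
\end{equation}
Here $a'$ runs over the $\ell+1$ elements obtained from $a$ by replacing its $i$th lattice with a sublattice of index $\ell$, and $a''$ is obtained by multiplying that lattice by $\ell$. These operators commute and are defined over $\QQ$. The operator $T_i$ multiplies degrees by $\ell+1$. The operator $S_i$ preserves degrees and has finite order. The operator $T_i^2-\ell S_i$ sends effective divisors to effective divisors.

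Choose a prime $r\ne\ell$. Let $H$ be the image of the compactly supported cohomology in $H^2(\Ycal_{\overline\QQ},\overline\QQ_r(1))$. Equivalently, $H$ is the middle intersection cohomology of $\Ycal^*$, twisted once.

\begin{theorem}[Harder, Langlands and Rapoport \cite{HLR}; Brylinski and Labesse \cite{BL}]\label{ES}
The operators $T_i$ and $S_i$ act semisimply on $H$. There is a Frobenius element $\sigma\in\Gal(\overline\QQ/\QQ)$ at $\ell$ with the following property. On the common eigenspace where $T_i=t_i$ and $S_i=s_i$, every eigenvalue of $\sigma$ has the form $\alpha_1\alpha_2/\ell$, where $\alpha_i$ is a root of $X^2-t_iX+\ell s_i$.
\end{theorem}

\begin{remark}
This is the description of $H$ by the Asai representation, and it covers the classes of $\omega_1,\omega_2$ on the components of $\Ycal$ as well as the cuspidal classes. The sign convention for the canonical model decides whether $\sigma$ is an arithmetic or a geometric Frobenius. This will not matter.

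The description at almost all primes implies it at our $\ell$. Indeed, by Chebotarev's theorem it identifies each cuspidal piece, up to semisimplification, with a Tate twist of the tensor induction of the Galois representation of a Hilbert eigenform. That representation is unramified at $\fl_1$ and $\fl_2$, with the stated characteristic polynomials \cite{Taylor}.
\end{remark}

\section{Rational functions and homologically trivial divisors}\label{Functions}

In this section $\Gamma$ is a torsion free congruence group and $Y=\Gamma\backslash\Hcal^2$. Let $u$ be a non-constant rational function on $Y$. It becomes a morphism to $\PP^1$ on a blowup of $\overline Y$. The pullback of $K_{Y^*}$ has degree zero on the boundary curves and on the exceptional curves. So by \eqref{degalg}, the divisors $\{u=t\}$ on $Y$ all have the same degree, which we call $\deg u$.

The next proposition is Abramovich's argument \cite{Abramovich} in dimension two. The inequality behind it is due to Li and Yau \cite{LiYau} for compact Riemann surfaces, and to Bourguignon, Li and Yau \cite{BLY} for projective manifolds.

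\begin{proposition}\label{gonality}
Every non-constant rational function $u$ on $Y$ has $\deg u\ge\frac{975}{8192}\vol(Y)$.
\end{proposition}

\begin{proof}
Identify $\PP^1$ with the unit sphere in $\RR^3$, whose area form $\theta$ has total mass $4\pi$. Write $u=(u_1,u_2,u_3)$. The Riemannian measure on $Y$ is $dv=4\pi^2\omega_1\wedge\omega_2$, and its image under $u$ has no atoms. By Hersch's lemma \cite{Hersch}, we can compose $u$ with a M\"obius transformation so that $\int u_j\,dv=0$ for $j=1,2,3$. This does not change $\deg u$.

The map $u$ is conformal in each variable separately, so
\[
\sum_j|\nabla u_j|^2\,dv=2\,u^*\theta\wedge2\pi\omega .
\]
Integrating along the fibers of $u$ gives $\int_Yu^*\theta\wedge\omega=4\pi\deg u$. The $u_j$ are thus bounded, smooth outside a finite set, and of finite energy. A point has capacity zero and $Y$ is complete, so they lie in the form domain of the Laplacian. Theorem~\ref{gap} now gives
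\[
\lambda\cdot4\pi^2\vol(Y)=\lambda\int_Y\sum_ju_j^2\,dv\ \le\ \int_Y\sum_j|\nabla u_j|^2\,dv=16\pi^2\deg u.\qedhere
\]
\end{proof}

\begin{proposition}\label{homologous}
Let $E_+\ne E_-$ be effective divisors on $Y$ with the same class in $H^2(Y,\QQ)$. Then $\deg E_+\ge\frac{975}{8192}\vol(Y)$.
\end{proposition}

\begin{proof}
Put $E=E_+-E_-$. The kernel of $H^2(\overline Y,\QQ)\to H^2(Y,\QQ)$ is spanned by the classes of the boundary curves. So for some $k\ge1$, the divisor $kE$ extends to a divisor on $\overline Y$ whose class in $H^2(\overline Y,\ZZ)$ is zero. The fundamental group of $\overline Y$ is a quotient of $\Gamma$, so Theorem~\ref{CSP} gives $\operatorname{Pic}^0(\overline Y)=0$. Hence $kE$ is the divisor on $Y$ of a rational function $f$.

Since $\Hcal^2$ is simply connected, $f=u^k$ for a meromorphic function $u$ on $\Hcal^2$. The group $\Gamma$ multiplies $u$ by $k$th roots of unity, so $u$ is invariant under a subgroup $\Gamma'$ of finite index. By Theorem~\ref{CSP}, $\Gamma'$ is a congruence group. On $Y'=\Gamma'\backslash\Hcal^2$ the function $u$ is rational, because $u^k$ is. Its divisor is the pullback of $E$. So $u$ is not constant, and its divisor of zeros is at most the pullback of $E_+$. Apply Proposition~\ref{gonality} to $Y'$ and divide by $[\Gamma:\Gamma']$.
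\end{proof}

We have no control over $k$ or over the level of $\Gamma'$. None is needed, because the constant in Theorem~\ref{gap} is the same for all levels.

\section{The degree of a non-special curve}\label{Degree}

We work on the surface $\Ycal$ of Section~\ref{Hecke}, with $\sigma$ as in Theorem~\ref{ES}. Put $S=S_1S_2$. On divisors defined over $\overline\QQ$, consider the operators
\begin{equation}\label{defP}
\begin{aligned}
P_+&=\ell\,\sigma^4+\bigl(S_2(T_1^2-\ell S_1)+S_1(T_2^2-\ell S_2)\bigr)\sigma^2+\ell\,S^2,\\
P_-&=T_1T_2\,(\sigma^3+S\sigma).
\end{aligned}
\end{equation}
Both send effective divisors to effective divisors, and both multiply degrees by $2(\ell+1)^2$.

\begin{lemma}\label{relation}
If $Z$ is a divisor on $\Ycal$ defined over $\overline\QQ$, then $P_+Z$ and $P_-Z$ have the same class in $H^2(\Ycal,\QQ)$.
\end{lemma}

\begin{proof}
The intersection form on the boundary curves of $\overline\Ycal$ is negative definite. So $Z$ extends to a $\QQ$-divisor on $\overline\Ycal$ that is orthogonal to all of them. The class of this extension vanishes on the boundary, and so it comes from compactly supported cohomology. Thus the class of $Z$ lies in $H$.

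Let $H_{\rm alg}\subseteq H$ be the span of all these classes. It is stable under the commuting operators $T_i$, $S_i$ and $\sigma$. Each $Z$ has a finite Galois orbit, so $\sigma$ has finite order on $H_{\rm alg}$. Hence $H_{\rm alg}$ has a basis of common eigenvectors.

Take one, with eigenvalues $t_i$, $s_i$ and $\zeta$, and put $s=s_1s_2$. The four products $\alpha_1\alpha_2$ in Theorem~\ref{ES} are the roots of
\[
X^4-t_1t_2X^3+(\ell s_2t_1^2+\ell s_1t_2^2-2\ell^2s)X^2-\ell^2s\,t_1t_2X+\ell^4s^2 .
\]
So this polynomial vanishes at $X=\ell\zeta$. Its value there is $\ell^3$ times the eigenvalue of $P_+-P_-$. Therefore $P_+=P_-$ on $H_{\rm alg}$, and the lemma follows by comparing \'etale and singular cohomology.
\end{proof}

For a non-special curve, this relation holds in cohomology but fails for the divisors themselves.

\begin{lemma}\label{nonzero}
If $C\subset\Ycal$ is a non-special curve defined over $\overline\QQ$, then $P_+C\ne P_-C$.
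\end{lemma}

\begin{proof}
Suppose $P_+C=P_-C$. The orbit of $C$ under the group generated by $\sigma,S_1,S_2$ is finite, and $P_+-P_-$ kills every curve in it. Let $Z$ be the sum of these curves. Then $\sigma,S_1,S_2$ fix $Z$, so \eqref{defP} gives
\begin{equation}\label{square}
T_1^2Z+T_2^2Z=2\,T_1T_2Z .
\end{equation}

Choose $a_0\in\Lcal$ with $C\subset\Gamma_{a_0}\backslash\Hcal^2$, and let $\tilde C$ be a branch of $C$. Let $\Sigma$ be the set of $a\in\Lcal$ for which $\tilde C$ occurs in $Z_a$. It contains $a_0$. The group $\GL_2(F)^+$ permutes transitively the components of the preimage in $\Hcal^2\times\Lcal$ of any curve on $\Ycal$. Since $Z$ has finitely many components, $\Sigma$ is a finite union of orbits under the stabilizer of $\tilde C$ in $\GL_2(F)^+$. By Lemma~\ref{stabilizer}, $\Sigma$ is then contained in finitely many orbits of $F^\times\Gamma_{a_0}$.

The lattices in $\Lcal_1$, taken up to scaling, are the vertices of a regular tree of valence $\ell+1$. Let $\delta(a)$ be the distance in this tree between the vertices given by $a$ and $a_0$. The group $F^\times\Gamma_{a_0}$ fixes the vertex of $a_0$, so $\delta$ is constant on its orbits. Hence $\delta$ attains a maximum $R$ on $\Sigma$, say at $a$.

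Replace the first lattice of $a$ by a lattice containing it with index $\ell^2$, chosen so that the resulting element $b\in\Lcal$ has $\delta(b)=R+2$. By \eqref{defT}, $Z_a$ is one of the summands of $(T_1^2Z)_b$. So $\tilde C$ occurs in the left side of \eqref{square} at $b$. The summands of $(T_1T_2Z)_b$ are divisors $Z_{b'}$ with $\delta(b')\ge R+1$, and none of these contains $\tilde C$. This contradicts \eqref{square}.
\end{proof}

\begin{theorem}\label{Main}
Let $Y$ be a Hilbert modular surface of level $n$ for a real quadratic field $F$. Let $\ell\nmid n$ be a prime that splits in $F$. Then every non-special curve $C\subset Y$ satisfies
\[
\deg C\ \ge\ \frac{\vol(Y)}{17\,(\ell+1)^2}.
\]
\end{theorem}

\begin{proof}
Replacing $n$ by a multiple prime to $\ell$, we may assume $n\ge3$. Then some component of $\Ycal$ covers $Y$. A curve $C'$ above $C$ on that component is non-special, and $\deg C'/V\le\deg C/\vol(Y)$. So we may assume that $C\subset\Ycal$, and we must show $\deg C\ge V/(17(\ell+1)^2)$.

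Suppose $C$ is not defined over $\overline\QQ$. Then $\tau C\ne C$ for some $\tau\in\Aut(\CC/\overline\QQ)$. This $\tau$ acts trivially on the components and on the \'etale cohomology of $\Ycal$. So $C$ and $\tau C$ have the same class, and Proposition~\ref{homologous} gives $\deg C\ge\frac{975}{8192}V$, which is enough.

Suppose $C$ is defined over $\overline\QQ$. By Lemmas~\ref{relation} and~\ref{nonzero}, the effective divisors $P_+C$ and $P_-C$ have the same class, but differ on some component of $\Ycal$. Proposition~\ref{homologous} on that component gives
\[
2(\ell+1)^2\deg C=\deg P_+C\ \ge\ \frac{975}{8192}\,V .
\]
The theorem follows since $16384/975<17$.
\end{proof}

\begin{remark}\label{sharp}
The dependence on the volume cannot be improved. Fix a non-special curve $C_0$ on a surface $Y_0$ of level $1$. On any congruence cover $Y$ of $Y_0$, the curves above $C_0$ are non-special and have degree at most $(\deg C_0/\vol(Y_0))\vol(Y)$. As the field varies, McMullen's Teichm\"uller curves \cite{McMullen} are non-special curves at level $1$. Their degree is at most $9\vol(Y)$, by Bainbridge's formula for their Euler characteristic \cite{Bainbridge} and the Schwarz--Pick lemma.

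Special curves do have to be excluded. For $\Gamma=\Gamma(\Ocal^2,p)$ and fixed $F$, the volume grows like $p^6$, while the degree of the image of the diagonal grows like $p^3$.
\end{remark}

\section{Monodromy and torsion of abelian surfaces}\label{Applications}

Let $B$ be a smooth projective complex curve of genus $g$. Let $A$ be a non-isotrivial abelian surface over $\CC(B)$ with $\Ocal\subseteq\End(A)$. Let $U\subseteq B$ be the locus of good reduction. Its complement is the set of points with nontrivial local monodromy.

Identify the first homology of a fiber with a lattice $\Lambda\subset F^2$. Since $A$ has an $\Ocal$-linear polarization, the monodromy group $M$ lies in $\SL(\Lambda)$. The rational torsion points of $A$ are the elements of $F^2/\Lambda$ fixed by $M$. With a suitable choice of the identification, the periods give a non-constant equivariant holomorphic map $\phi=(\phi_1,\phi_2)$ from the universal cover of $U$ to $\Hcal^2$. The stable Faltings height of $A$ is
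\[
h=\frac12\int_U\phi^*\omega .
\]
The Schwarz--Pick lemma, applied to $\phi_1$ and $\phi_2$, gives
\begin{equation}\label{Arakelov}
h\ \le\ 2g-2+\#(B\setminus U).
\end{equation}
If $\Gamma\supseteq M$ is a congruence group, then the image of $U$ is dense in a curve $C\subset\Gamma\backslash\Hcal^2$, and
\begin{equation}\label{hdeg}
\deg C\ \le\ 2h .
\end{equation}
We call $A$ \emph{special} if $C$ is special. This does not depend on $\Gamma$. Lemma~\ref{specialcase} below shows that $A$ is non-special whenever its geometric endomorphism ring is $\Ocal$.

\begin{theorem}\label{monodromy}
Suppose $A$ is non-special. Let $i_N$ be the index of the image of $M$ in $\SL(\Lambda/N\Lambda)$, and let $\ell\nmid N$ be a prime that splits in $F$. Then
\[
D^{3/2}\,i_N\ \le\ 12240\,(\ell+1)^2\,h .
\]
\end{theorem}

\begin{proof}
The group $\Gamma=M\cdot\Gamma(\Lambda,N)$ has level $N$ and index $i_N$ in $\SL(\Lambda)$. By \eqref{Siegel}, allowing a factor $2$ for $\pm1$, the volume of $\Gamma\backslash\Hcal^2$ is at least $D^{3/2}i_N/360$. Now combine Theorem~\ref{Main} with \eqref{hdeg}.
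\end{proof}

The special case reduces to the areas of modular and Shimura curves. We will use the following observation twice. If $\gamma\in\SL(\Lambda)$ fixes a point of $F^2/\Lambda$ with annihilator $\fn$, then multiplying by the adjugate of $\gamma-1$ shows that
\begin{equation}\label{trace}
2-\tr\gamma=\det(\gamma-1)\in\fn .
\end{equation}

\begin{lemma}\label{specialcase}
Suppose $A$ is special. Then its geometric endomorphism algebra contains a quaternion algebra. If $A$ has a rational point of prime order $p$, then $h\ge(p^2-1)/24$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the stabilizer of the point in $\SL(\Lambda)$, or all of $\SL(\Lambda)$ for the first claim. The image of $\phi$ lies in a branch $\{(z,\gamma z)\}$ of $C$. Let $\Delta$ be the stabilizer of this branch in $\Gamma$. Then $\deg C=2\int_{\Delta\backslash\Hcal}\omega_1$, so $\Delta$ is a lattice in $\SL_2(\RR)$ under the first embedding.

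Every $\xi\in\Delta$ satisfies $\xi^{(2)}=\pm\gamma\xi^{(1)}\gamma^{-1}$. The sign is $+$ on a subgroup $\Delta^+$ of index at most $2$, and the elements of $\Delta^+$ have traces in $\ZZ$. So $Q=\QQ[\Delta^+]$ is an indefinite quaternion algebra over $\QQ$ \cite[Theorem 3.2.1]{MR}, and $\ZZ[\Delta^+]$ is an order in it. The algebra $Q\otimes\RR=\{(\xi,\gamma\xi\gamma^{-1}):\xi\in M_2(\RR)\}$ contains the complex structure at each point $(z,\gamma z)$. The commutant of $Q$ in $\End_\QQ(F^2)$ is a quaternion algebra. It commutes with these complex structures and with $M\cap\Delta^+$, so it lies in the geometric endomorphism algebra of $A$.

For the second claim, let $Q^1$ be the group of norm one elements of a maximal order containing $\ZZ[\Delta^+]$. By \cite[Section 11.1]{MR}, $\int_{Q^1\backslash\Hcal}\omega_1=\frac16\prod(q-1)$, where $q$ runs over the primes ramified in $Q$. By \eqref{trace}, all traces in $\Delta^+$ are $\equiv2\bmod p$. We apply strong approximation.

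If $p$ is unramified in $Q$, then $Q^1$ maps onto $\SL_2(\FF_p)$ and the image of $\Delta^+$ is unipotent. So $[Q^1:\Delta^+]\ge p^2-1$. If $p$ is ramified, then $Q^1$ maps onto the norm one group of $\FF_{p^2}$ and the image of $\Delta^+$ is trivial. So $[Q^1:\Delta^+]\ge p+1$, and the product contains the factor $p-1$. In both cases
\[
2h\ \ge\ \deg C\ \ge\ \int_{\Delta^+\backslash\Hcal}\omega_1\ \ge\ \frac{p^2-1}{12}.\qedhere
\]
\end{proof}

To pass from the height to the genus we must bound the number of bad fibers. The method is that of Bakker and Tsimerman \cite{BT}, including the use of the plurisubharmonic function $-\sqrt{y_1y_2}$.

\begin{lemma}\label{cusps}
There is an absolute constant $n_0$ with the following property. If $A$ has a rational torsion point whose annihilator $\fn$ satisfies $|\fn|\ge n_0$, then $h\le4(g-1)$.
\end{lemma}

\begin{proof}
Let $x$ be the point, and let $d(\fn)$ be the number of ideals dividing $\fn$. We will show that for $|\fn|>16$,
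\begin{equation}\label{badfibers}
\#(B\setminus U)\ \le\ 2\pi\,d(\fn)\,|\fn|^{-1/2}\,h .
\end{equation}
At most two primes of $F$ lie over each rational prime, so $d(\fn)=O(|\fn|^{1/4})$ uniformly in $F$. For large $|\fn|$ the right side of \eqref{badfibers} is then at most $h/2$, and the lemma follows from \eqref{Arakelov}.

\emph{Cusp neighborhoods.} For nonzero $v=(v_1,v_2)\in F^2$ and $z\in\Hcal^2$, put
\[
\|v\|_z^2=\prod_{i=1}^2\frac{|v_1^{(i)}-z_iv_2^{(i)}|^2}{y_i}.
\]
This is invariant under $\SL_2(F)$, and $\|v\|_z\|v'\|_z\ge|\mathrm{Nm}_{F/\QQ}\det(v,v')|$. Let $\fc$ be the fractional ideal generated by $\det(\Lambda,\Lambda)$. For a line $L=Fv$, define $\fa_v$ by $L\cap\Lambda=\fa_vv$. The point $x$ determines a free direct summand of rank one in $\Lambda/\fn\Lambda$. Let $\fd_L$ be the largest divisor of $\fn$ modulo which $L\cap\Lambda$ agrees with this summand. The function
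\[
\nu_L(z)=\frac{|\fd_L\,\fc|}{|\fa_v|^2\,\|v\|_z^2}
\]
does not depend on the choice of $v$. If $L'=Fv'$ is another line with $\fd_{L'}=\fd_L$, then $\fa_v\fa_{v'}\det(v,v')$ is a nonzero fractional ideal contained in $\fd_L\fc$. This gives $\nu_L\nu_{L'}\le1$. So at each point of $\Hcal^2$, at most $d(\fn)$ lines have $\nu_L>1$.

Let $\psi(t)=\log t-2\sqrt t+2$ for $t\ge1$ and $\psi(t)=0$ for $t\le1$. This function is $C^1$ and nonpositive. The sum $\Psi=\sum_L\psi(\nu_L)$ is locally finite and invariant under $M$. Normalize $dd^c$ so that $dd^c\log|q|$ is the unit mass at $q=0$. In suitable coordinates $\nu_L$ is a constant times $y_1y_2$. So $dd^c\log\nu_L=-\omega$, while $-\sqrt{\nu_L}$ is convex and hence plurisubharmonic. Therefore
\begin{equation}\label{psh}
dd^c\Psi+d(\fn)\,\omega\ \ge\ 0 .
\end{equation}

\emph{Bad fibers.} Let $\gamma\ne1$ be the local monodromy at a point of $B\setminus U$. It is quasi-unipotent, so both conjugates of $2-\tr\gamma$ lie in $[0,4]$. Since $|\fn|>16$, \eqref{trace} forces $\tr\gamma=2$. After a change of coordinates in $\SL_2(F)$, we have $\gamma=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ with $b\ne0$. Put $v=(1,0)$ and $L=Fv$, so that $\gamma w=w+b\det(v,w)v$. Because $\gamma$ preserves $\Lambda$, the ideal $\fb=b\,\fc\,\fa_v^{-2}$ is integral. Because $\gamma$ fixes $x$, the ideal $\fn$ divides $\fb\,\fd_L$.

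Let $q=e^{2\pi i\tau}$ be a local parameter at the point. The function $\exp(2\pi i\phi_j(\tau)/|b^{(j)}|)$ is bounded and holomorphic on a punctured $q$-disc, with winding number $\pm1$. So it is $q$ times a unit, and $\operatorname{Im}\phi_j(\tau)=|b^{(j)}|\operatorname{Im}\tau+O(1)$. It follows that $\nu_L(\phi(\tau))\sim|\fb\,\fd_L|(\operatorname{Im}\tau)^2$. Hence
\[
\Psi\circ\phi\ \le\ \psi(\nu_L\circ\phi)\ \le\ \left(\frac{|\fn|^{1/2}}{\pi}+o(1)\right)\log|q|\qquad\text{as } q\to0 .
\]
The form $\phi^*\omega$ has the local potential $-\log(\nu_L\circ\phi)$, which is bounded above and is $O(\log\operatorname{Im}\tau)$. So by \eqref{psh}, the current $dd^c(\Psi\circ\phi)+d(\fn)\phi^*\omega$ is a positive measure on all of $B$. It has mass at least $|\fn|^{1/2}/\pi$ at each point of $B\setminus U$, and its total mass is $2d(\fn)h$. This proves \eqref{badfibers}.
\end{proof}

\begin{theorem}\label{torsion}
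Let $B$ be a smooth projective complex curve of genus $g$. Let $A$ be a non-isotrivial abelian surface over $\CC(B)$ such that $\End(A)\otimes\QQ$ contains a real quadratic field $F$.
\begin{enumerate}
\item If $A$ has a rational point of prime order $p$, then $p\le c\sqrt{g+1}$.
\item Suppose the endomorphism ring of $A$, over both $\CC(B)$ and its algebraic closure, is the maximal order of $F$. Then for every $\epsilon>0$, the rational torsion subgroup has exponent at most $c_\epsilon(g+1)^{1/2+\epsilon}$ and order at most $c_\epsilon(g+1)^{2/3+\epsilon}$.
\end{enumerate}
The constant $c$ is absolute, $c_\epsilon$ depends only on $\epsilon$, and both are effective.
\end{theorem}

\begin{proof}
Suppose first that $\Ocal\subseteq\End(A)$ and that $A$ is non-special. A finite $\Ocal$-module of rational torsion points has the form $\Ocal/\fn\oplus\Ocal/\fm$ with $\fm\mid\fn$. Let $N\le|\fn|$ be its exponent. Its pointwise stabilizer in $\SL(\Lambda)$ contains $M\cdot\Gamma(\Lambda,N)$, so
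\[
i_N\ \ge\ |\fn|^2|\fm|\prod_{\fp\mid\fn}\bigl(1-|\fp|^{-2}\bigr)\ \ge\ \frac{|\fn|^2|\fm|}{\zeta(2)^2}.
\]
Let $w(k)$ be the number of primes dividing $k$. Proposition~\ref{smallprime} gives a split prime $\ell\nmid N$ with $(\ell+1)^2=O(3^{8w(N)}3^{8w(D)}D)$. Since $3^{8w(D)}=O(D^{1/2})$, Theorem~\ref{monodromy} gives $i_N=O(3^{8w(N)}h)$. By Lemma~\ref{cusps},
\begin{equation}\label{final}
|\fn|^2|\fm|=O\bigl(3^{8w(N)}(g+1)\bigr)
\end{equation}
when $|\fn|\ge n_0$, and \eqref{final} is trivial when $|\fn|<n_0$. The left side is at least $N^2$ and at least $(|\fn||\fm|)^{3/2}$. Also $3^{8w(N)}=O_\epsilon(N^\epsilon)$. The surfaces in (2) are non-special by Lemma~\ref{specialcase}, so (2) follows.

Taking $N=p$ in \eqref{final} proves (1) when $\Ocal\subseteq\End(A)$ and $A$ is non-special. When $\Ocal\subseteq\End(A)$ and $A$ is special, (1) follows from Lemmas~\ref{specialcase} and~\ref{cusps}.

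In general, $A$ is isogenous over $\CC(B)$ to a surface $A'$ with $\Ocal\subseteq\End(A')$. The Galois modules $A[p]$ and $A'[p]$ have the same composition factors. So for some prime $\fp\mid p$, the two-dimensional $\Ocal/\fp$-representation $A'[\fp]$ has a trivial composition factor. Its determinant is trivial, so both factors are trivial and it has a nonzero fixed vector. Thus $A'$ also has a rational point of order $p$, and the previous cases apply to $A'$.
\end{proof}

\begin{example}
The exponents $1/2$ and $2/3$ cannot be lowered. Fix one surface $A$ as in part (2), and let $\fp$ be a prime of $F$ of prime norm $p$. A nonzero point of $A[\fp]$ becomes rational on a cover of $B$ of degree less than $p^2$. All $p^2$ points of $A[\fp]$ become rational on a cover of degree less than $p^3$. These covers are unramified over $U$, so their genera are $O(p^2)$ and $O(p^3)$.
\end{example}

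\appendix

\section{A small split prime}\label{Split}

\begin{proposition}\label{smallprime}
Let $N\ge1$, and let $w$ be the number of primes dividing $2DN$. There is a prime $\ell\nmid N$ that splits in $F$ and satisfies $\ell=O(3^{4w}\sqrt D)$, with an absolute constant.
\end{proposition}

\begin{proof}
For a prime $q$, let $e(q)$ be the number of solutions of $x^2\equiv D\bmod q$. Then $e(q)\le2$ and $e(2)=1$, so $1-e(q)/q\ge1/3$. Put $J=3^{2w}+1$, and consider the $J$ integers $x$ with $\sqrt D+1<x<\sqrt D+1+J$. By inclusion and exclusion, the number of them with $\gcd(x^2-D,2DN)=1$ is at least
\[
J\prod_{q\mid2DN}\Bigl(1-\frac{e(q)}q\Bigr)-\prod_{q\mid2DN}\bigl(1+e(q)\bigr)\ \ge\ 3^{-w}J-3^w\ >\ 0 .
\]
For such an $x$ we have $1<x^2-D<2\sqrt D(J+1)+(J+1)^2$. Let $\ell$ be any prime factor of $x^2-D$. Then $\ell\nmid2DN$ and $D$ is a square modulo $\ell$, so $\ell$ splits in $F$.
\end{proof}

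\section{Notation}\label{Notation}

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|}
\hline
\textbf{Symbol} & \textbf{Meaning} & \textbf{Section}\\ \hline
$F$, $\Ocal$, $D$ & real quadratic field, its integers, its discriminant & \ref{HMS}\\ \hline
$|\fa|$ & norm of the fractional ideal $\fa$ & \ref{HMS}\\ \hline
$\Gamma(\Lambda,n)$ & principal congruence subgroup of $\SL(\Lambda)$ & \ref{HMS}\\ \hline
$Y$, $Y^*$, $\overline Y$ & Hilbert modular surface and its compactifications & \ref{HMS}\\ \hline
$\vol(Y)$, $\deg C$ & $\int_Y\omega_1\wedge\omega_2$ and $\int_C(\omega_1+\omega_2)$ & \ref{HMS}\\ \hline
$\tilde C$ & branch of $C$ in $\Hcal^2$ & \ref{SpecialCurves}\\ \hline
$\Ycal$, $V$ & adelic surface and the volume of one component & \ref{Hecke}\\ \hline
$T_i$, $S_i$, $\sigma$ & Hecke operators at $\fl_i$, Frobenius at $\ell$ & \ref{Hecke}\\ \hline
$P_+$, $P_-$ & the two sides of the Frobenius relation & \ref{Degree}\\ \hline
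$M$, $i_N$ & monodromy group and its index modulo $N$ & \ref{Applications}\\ \hline
$h$, $g$ & stable Faltings height of $A$, genus of $B$ & \ref{Applications}\\ \hline
\end{tabular}
\end{center}

\begin{thebibliography}{99}

\bibitem{Abramovich} D. Abramovich, \emph{A linear lower bound on the gonality of modular curves}, Internat. Math. Res. Notices (1996), 1005--1011.

\bibitem{Bainbridge} M. Bainbridge, \emph{Euler characteristics of Teichm\"uller curves in genus two}, Geom. Topol. 11 (2007), 1887--2073.

\bibitem{BT} B. Bakker and J. Tsimerman, \emph{The geometric torsion conjecture for abelian varieties with real multiplication}, J. Differential Geom. 109 (2018), 379--409.

\bibitem{BB} V. Blomer and F. Brumley, \emph{On the Ramanujan conjecture over number fields}, Ann. of Math. 174 (2011), 581--605.

\bibitem{BLY} J.-P. Bourguignon, P. Li and S.-T. Yau, \emph{Upper bound for the first eigenvalue of algebraic submanifolds}, Comment. Math. Helv. 69 (1994), 199--207.

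\bibitem{BL} J.-L. Brylinski and J.-P. Labesse, \emph{Cohomologie d'intersection et fonctions $L$ de certaines vari\'et\'es de Shimura}, Ann. Sci. \'Ecole Norm. Sup. 17 (1984), 361--412.

\bibitem{Chevalley} C. Chevalley, \emph{Deux th\'eor\`emes d'arithm\'etique}, J. Math. Soc. Japan 3 (1951), 36--44.

\bibitem{DvH} M. Derickx and M. van Hoeij, \emph{Gonality of the modular curve $X_1(N)$}, J. Algebra 417 (2014), 52--71.

\bibitem{Edixhoven} B. Edixhoven, \emph{On the Andr\'e--Oort conjecture for Hilbert modular surfaces}, in Moduli of Abelian Varieties, Progr. Math. 195, Birkh\"auser, 2001, 133--155.

\bibitem{vdG} G. van der Geer, \emph{Hilbert Modular Surfaces}, Springer, 1988.

\bibitem{HLR} G. Harder, R. P. Langlands and M. Rapoport, \emph{Algebraische Zyklen auf Hilbert--Blumenthal-Fl\"achen}, J. Reine Angew. Math. 366 (1986), 53--120.

\bibitem{Hersch} J. Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris S\'er. A 270 (1970), 1645--1648.

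\bibitem{HZ} F. Hirzebruch and D. Zagier, \emph{Intersection numbers of curves on Hilbert modular surfaces and modular forms of Nebentypus}, Invent. Math. 36 (1976), 57--113.

\bibitem{vHS} M. van Hoeij and H. Smith, \emph{A divisor formula and a bound on the $\QQ$-gonality of the modular curve $X_1(N)$}, Res. Number Theory 7 (2021).

\bibitem{HwangTo} J.-M. Hwang and W.-K. To, \emph{Uniform boundedness of level structures on abelian varieties over complex function fields}, Math. Ann. 335 (2006), 363--377.

\bibitem{LiYau} P. Li and S.-T. Yau, \emph{A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces}, Invent. Math. 69 (1982), 269--291.

\bibitem{Li} Z. Li, \emph{Low genus curves on compact Shimura surfaces}, arXiv:2502.11582.

\bibitem{LooperYap} N. Looper and J. W. Yap, \emph{Uniform boundedness of small points on abelian varieties over function fields}, arXiv:2603.23396.

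\bibitem{MR} C. Maclachlan and A. W. Reid, \emph{The Arithmetic of Hyperbolic 3-Manifolds}, Springer, 2003.

\bibitem{McMullen} C. T. McMullen, \emph{Billiards and Teichm\"uller curves on Hilbert modular surfaces}, J. Amer. Math. Soc. 16 (2003), 857--885.

\bibitem{Mem} S. Memariansorkhabi, \emph{Sparsity of rational points on torsion level covers of Hilbert modular varieties}, arXiv:2609.30033.

\bibitem{Nadel} A. M. Nadel, \emph{The nonexistence of certain level structures on abelian varieties over complex function fields}, Ann. of Math. 129 (1989), 161--178.

\bibitem{RT} E. Rousseau and F. Touzet, \emph{Curves in Hilbert modular varieties}, Asian J. Math. 22 (2018).

\bibitem{Serre} J.-P. Serre, \emph{Le probl\`eme des groupes de congruence pour $\SL_2$}, Ann. of Math. 92 (1970), 489--527.

\bibitem{Taylor} R. Taylor, \emph{On Galois representations associated to Hilbert modular forms}, Invent. Math. 98 (1989), 265--280.

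\end{thebibliography}

\end{document}
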